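# The Oka principle for proper holomorphic embeddings of Stein manifolds in codimension at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for $q\ge2$, the existence of a proper holomorphic embedding of an $n$-dimensional Stein manifold in $\mathbb C^{n+q}$ is a purely topological question. In particular, a Stein manifold that immerses in $\mathbb C^M$, $M>n$, embeds properly in $\mathbb C^{M+1}$. Every parallelizable Stein manifold, and hence every domain of holomorphy in $\mathbb C^n$, embeds properly in $\mathbb C^{n+2}$.

## 1. Introduction

Lárusson and Ritter [LR] study a *strong Oka principle*, which asks when topological data can be realized by a proper holomorphic embedding. They treat planar domains in $\mathbb C\times\mathbb C^*$. Behind their work lies the classical problem of deciding which Stein manifolds embed properly in a given $\mathbb C^N$.

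The best general results for an $n$-dimensional Stein manifold $X$ are the following.

- Remmert, Narasimhan and Bishop embedded $X$ properly in $\mathbb C^{2n+1}$. For a strong Oka principle in this range, see [AFRW].
- Eliashberg and Gromov [EG] and Schürmann [Sc] reduced the dimension to $[3n/2]+1$ for $n\ge2$. By Forster's examples [Fo], this is the best bound that depends only on $n$.
- Immersions obey an Oka principle, due to Eliashberg and Gromov [Gr, §2.1.5]. For $M>n$, the manifold $X$ immerses in $\mathbb C^M$ if and only if $TX$ is a subbundle of the trivial bundle of rank $M$.

To my knowledge, no corresponding criterion was known for embeddings, and $[3n/2]+1$ was the best bound even for general domains of holomorphy. We solve the problem in every codimension at least two.

**Theorem A.** *Let $X$ be a Stein manifold of dimension $n$, and let $q\ge2$. The following are equivalent.*

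(a) *$X$ admits a proper holomorphic embedding in $\mathbb C^{n+q}$.*

(b) *$X$ admits a proper smooth embedding in $\mathbb R^{2n+2q}$ whose normal bundle underlies a complex vector bundle $E$ with $TX\oplus E$ trivial.*

(c) *There are a complex vector bundle $E\to X$ of rank $q$ with $TX\oplus E$ trivial, and a contractible space $\mathcal C$ that contains the total space of $E$ as an open subset and the zero section $X$ as a closed subset.*

**Corollary B.** *Let $X$ be a Stein manifold of dimension $n$.*

1. *If $X$ immerses holomorphically in $\mathbb C^M$, $M>n$, then it embeds properly in $\mathbb C^{M+1}$.*
2. *If $X$ is parallelizable, then it embeds properly in $\mathbb C^{n+2}$. This covers all domains of holomorphy in or over $\mathbb C^n$, all contractible Stein manifolds, and all Stein Lie groups.*
3. *If $X$ has the homotopy type of a $d$-dimensional CW complex, then it embeds properly in codimension $\max\{2,[d/2]+1\}$.*
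4. *If moreover $d\le2q$ and $q\ge2$, then $X$ embeds properly in $\mathbb C^{n+q}$ if and only if the component of $c(TX)^{-1}$ in $H^{2q}(X;\mathbb Z)$ vanishes.*
5. *Let $h:X'\to X$ be a homotopy equivalence of Stein manifolds with $h^*TX$ stably isomorphic to $TX'$. If $X$ embeds properly in codimension $q\ge2$, then so does $X'$.*

Part 2 improves the known bound for all $n\ge4$. Part 3 with $d=n\ge2$ is the Eliashberg–Gromov–Schürmann theorem, which our proof does not use. Part 4 shows that Forster's obstruction is the only obstruction to embedding a Stein manifold of dimension $2m\ge4$ properly in $\mathbb C^{3m}$.

The hypothesis $q\ge2$ is essential to the method. We do not settle codimension one. That case includes the problem of embedding open Riemann surfaces in $\mathbb C^2$, and the question in [LR] about null-homotopic embeddings $\mathbb C^*\to\mathbb C\times\mathbb C^*$.

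**Method.** The proof is a back-and-forth construction. Section 3 enlarges the embedded part of $X$, using Kusakabe's Oka principle [Ku]. Section 4 enlarges the part of $\mathbb C^{n+q}$ in which the image is closed, by induction on dimension. The space $\mathcal C$ carries the topological information from one step to the next. The bumping scheme follows Forstnerič [F1]. Section 4 is inspired by Wold's use of automorphisms [Wo] and by Bishop's reduction of analytic polyhedra [Bi].

## 2. Conventions and quoted results

Throughout, $N=n+q$ and $q\ge2$. A *Runge compact* is a compact holomorphically convex subset of a Stein manifold. We write $\widehat K$ for the hull of $K$ and $K^\circ$ for its interior. "Convex" always means geometrically convex.

"Near $K$" means on some neighbourhood of $K$. In an *approximation near $K$*, the neighbourhood does not depend on the precision. An *embedding of* a compact set $K\subset X$ is an injective holomorphic immersion of a neighbourhood of $K$ into $\mathbb C^N$.

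### Hulls

We use the following standard facts.

**(H1)** A Runge compact has a basis of Runge compact neighbourhoods and a basis of open Stein Runge neighbourhoods. Hence a condition $\widehat K\subset W$, with $W$ open, survives small perturbations of $K$. If $u$ is plurisubharmonic (psh) near $\widehat K$, then $\max_{\widehat K}u=\max_Ku$. If $G$ is a holomorphic map to $\mathbb C^N$ near $\widehat K$, then $G(\widehat K)\subset\widehat{G(K)}$.

**(H2)** Let $P$ be a Runge compact and $V$ a closed analytic subset of a neighbourhood of $\widehat K$. If $K\subset P\cup V$, then $\widehat K\subset P\cup V$. To exclude a point $p$, use $gh^k$, where $g|_V=0$ and $g(p)=h(p)=1>\max_P|h|$.

**(H3)** Let $M\subset X$ be a Stein Runge domain, $G:M\to\mathbb C^N$ holomorphic, and $P$ a Runge compact. Every compact, relatively open subset of $G^{-1}(P)$ is a Runge compact in $X$.

**(H4)** Let $K$ be a Runge compact in a Stein manifold of dimension $d$. A map from a compact manifold of real dimension less than $d$, with boundary values outside $K$, is homotopic relative to the boundary to a map that avoids $K$. Indeed, $K$ has small neighbourhoods built from handles of index at most $d$.

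**(H5)** Let $K$ be compact, $Z$ a compact totally real submanifold with $\partial Z\subset K$, and $O$ a neighbourhood of $K$. Then $K\cup Z$ has a neighbourhood $W$ with the following property. If $K'$ lies in a small neighbourhood of $K$, if $Z'$ is $C^1$-close to $Z$, and if the hull of $K'\cup Z'$ lies in $W$, then this hull lies in $O\cup Z'$.

To prove (H5) (compare [LW]), cover $Z\setminus O$ by the middle parts of finitely many coordinate balls $V$ away from $K$, in which $Z'$ is a graph over $\mathbb R^d$ with small Lipschitz constant. Suppose a point $x\notin Z'$ of the hull lies in the middle part of $V$. Let $a\in Z'$ have the same projection to $\mathbb R^d$ as $x$. The psh function
$$|z-a|^2-2\sum_{j\le d}\big(\operatorname{Re}(z_j-a_j)\big)^2$$
is positive at $x$. It is nonpositive on $Z'$ and, if $W$ is thin, on $W\cap\partial V$. This contradicts Rossi's local maximum principle.

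### Quoted theorems

**(AL)** [AL] Let $\Theta$ be an injective holomorphic map to $\mathbb C^N$ near a compact convex set $Q\subset\mathbb C^N$. If $\Theta(Q)$ is Runge, then $\Theta$ can be approximated near $Q$ by automorphisms of $\mathbb C^N$.

**(K)** [Ku, Theorem 4.2] Let $V$ be Stein, $k\ge2$, and $S\subset V\times\mathbb C^k$ a Runge compact. Let $\Omega\subset V$ be open and Stein, and $L\subset\Omega$ a Runge compact. Suppose a continuous map $\Omega\to\mathbb C^k$ is holomorphic near $L$ and its graph misses $S$. Then it can be approximated on $L$ by holomorphic maps $\Omega\to\mathbb C^k$ whose graphs miss $S$.

**(B)** [Bi], [GR, VII.C] For $m\ge n$, almost proper maps are dense among holomorphic maps $X\to\mathbb C^m$. A map is *almost proper* if the preimage of each compact set has only compact components.

**(S)** [F1, Theorem 4.1] Let $K$, $B$, $K\cap B$ and $K\cup B$ be Stein compacts in $X$, with $\overline{K\setminus B}\cap\overline{B\setminus K}=\varnothing$. If a holomorphic map $\gamma$ is close to the identity near $K\cap B$, then $\gamma\circ\alpha=\beta$ near $K\cap B$. Here $\alpha$ and $\beta$ are injective holomorphic maps close to the identity near $K$ and $B$, respectively.

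**(E)** [DiFW], [DeFW, Theorem 1.1] Let $P\subset\mathbb C^N$ be a Runge compact with smooth strictly pseudoconvex boundary, and let $x\in\partial P$. Some automorphism of $\mathbb C^N$ maps $P\setminus\{x\}$ into an open ball and $x$ to its boundary.

**(G)** [Gr, §2.4.5], [EM, §19.3] Let $L$ be a compact set and $D$ a compact totally real submanifold in a complex manifold $V$. Let $f$ be a continuous map to a complex manifold $W$, defined near $L\cup D$, that is a holomorphic immersion near $L$. Suppose $df$ extends along $D$ to an injective complex bundle map $\theta:TV\to f^*TW$. After a $C^0$-small change away from $L$, the map $f$ is smooth, and along $D$ its differential is complex linear, injective, and homotopic to $\theta$ relative to $L$. This is the h-principle for totally real immersions.

**(M)** [F2, §3.8], [FFW] Suppose also that $V$ is Stein, that $\partial D\subset L$, and that $L$ and $L\cup D$ are Runge. Let $f$ be a smooth function, holomorphic near $L$, with $df$ complex linear along $D$. Then $f$ can be approximated on $L\cup D$, together with its differential, by holomorphic functions on $V$.

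By (H5), $L$ has small Runge compact neighbourhoods $L^+$ with $L^+\cup D$ Runge. So the approximation in (M) also holds near $L$.

### The exhaustion scheme

Let $L_0$ be a Runge compact. One can pass from a small neighbourhood of $L_0$ to an arbitrarily large compact set through finitely many Runge compacts, all containing a fixed neighbourhood of $L_0$. Three kinds of step are needed.

- *Restriction:* pass from $L$ to a Runge compact inside a given neighbourhood of $L$.
- *Noncritical step:* pass from $\{\rho\le a\}$ to the compact set $\{\rho\le b\}$. Here $\rho$ is smooth and strictly psh on a Stein Runge domain and has no critical value in $[a,b]$.
- *Handle:* pass from $L$ to $L\cup D$, where $D$ is a compact totally real disc with $\partial D\subset L$.

To see this, take a strictly psh Morse exhaustion $\rho$. At a critical level, say $0$, the construction in [F1, §6] and [F2, §3.11] gives a totally real disc $D$, numbers $0<t_0<c_0$, and a strictly psh function $\tau$ on $\{\rho<3c_0\}$ with no critical values in $(0,2c_0]$. They satisfy
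$$\{\rho\le-c_0\}\cup D\subset\{\tau\le0\}\subset\{\rho\le-t_0\}\cup D,\qquad \{\rho\le c_0\}\subset\{\tau\le2c_0\}\Subset\{\rho<3c_0\}.$$
Attach $D$ to $L=\{\tau\le0,\ \rho\le-t_0\}$, and continue with $\tau$.

We subdivide noncritical steps as follows. By compactness, it suffices to pass from $\{\rho\le t\}$ to $\{\rho\le t'\}$ for $t<t'$ close to a given $t_*\in[a,b]$. Take small closed coordinate balls $V'_1,\dots,V'_l$ whose interiors cover $\{\rho=t_*\}$. A partition of unity gives functions $\rho_j$, all $C^2$-close to $\rho-t_*$, with
$$\{\rho\le t\}=\{\rho_0\le0\}\subset\dots\subset\{\rho_l\le0\}=\{\rho\le t'\},\qquad \operatorname{supp}(\rho_j-\rho_{j-1})\subset (V'_j)^\circ. \tag{1}$$

## 3. Extending embeddings in the source

**Lemma 1.** *Let $F$ be an embedding of a Runge compact $K\subset X$, and let $P\subset\mathbb C^N$ be a Runge compact disjoint from $F(\partial K)$. Then $F$ can be approximated near $K$ by embeddings $F'$ such that, for every Runge compact $L\subset K$:*

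- *$F'(L)$ is Runge;*
- *$P\cup F'(L)$ is Runge, provided $K\cap F'^{-1}(P)\subset L^\circ$.*

*Proof.* Choose Runge compacts $K\Subset K_1\Subset K_2$ such that $F$ embeds $K_2$ and $K_2\cap F^{-1}(P)\subset K^\circ$.

*Step 1.* Let $W$ be a neighbourhood of $P\cup F(K_2)$. We approximate $F$ on $K_2$ by a holomorphic map $F'$ for which the hull of $P\cup F'(K_2)$ lies in $W$.

Fix $p\notin P\cup F(K_2)$. Since $N-1>n$, some complex line through $p$ misses $F(K_2)$. Choose affine coordinates $(z,w)\in\mathbb C^{N-2}\times\mathbb C^2$ centred at $p$ in which this line is $\{z=0,\ w_1=0\}$. Use maximum norms. For small $\delta>0$, we have $\max(|z|,|w_1|)>\delta$ on $F(K_2)$, and the polydisc $\Delta_p=\{|z|,|w|\le\delta\}$ misses $P$.

Let $(f,g)$ be any holomorphic map close to $F$ on $K_2$, written in these coordinates. By (B), we may take $f:X\to\mathbb C^{N-2}$ almost proper. Choose $R>\delta$ such that $|z|<R$ on $P$ and $|f|<R$ on $K_2$. Then $K_2$ lies in a compact, relatively open subset $K^*$ of $\{|f|\le R\}$. The set $A=K^*\cap\{|f|\le\delta\}$ is Runge by (H3).

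Near $A\cap K_2$ we have $|g_1|>\delta$. The inclusion of $\{|w_1|>\delta\}\simeq S^1$ in $\{|w|>\delta\}\simeq S^3$ is null-homotopic. Hence $g$ extends from a neighbourhood of $K_2$ to a continuous map on $X$ with $|g|>\delta$ on $A$. By (K), applied to $A\times\{|w|\le\delta\}$, we may take $g$ holomorphic.

Now $(f,g)$ maps $K^*\cap\{|f|<R\}$ properly into $\{|z|<R\}$. Its image is analytic and misses $\Delta_p$. By (H2), the hull of $P\cup(f,g)(K_2)$ misses $\Delta_p$. By (H1), this survives further small perturbations. All the hulls in question lie in a fixed closed ball. Cover the part of this ball outside $W$ by finitely many $\Delta_p$, and treat them in turn.

*Step 2.* For a Runge compact $L$, let $\rho_L\ge0$ be a continuous psh function on $X$ with zero set $L$. Let $\pi$ be a holomorphic left inverse of $F$ near $F(K_2)$. The function $u=\rho_K\circ\pi$, extended by zero near $P$, is psh on a neighbourhood $W$ of $P\cup F(K_2)$.

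Take $F'$ from Step 1 for this $W$. Then $u$ is nearly zero on $P\cup F'(K)$ and bounded away from zero on $F'(\partial K_1)$. So the hull $H$ of $P\cup F'(K)$ misses $F'(\partial K_1)$, and $F'(K_1)$ is analytic near $H$. By (H2), $H\subset P\cup F'(K_1)$, and the hull of $F'(K)$ lies in $F'(K_1)$.

Let $\pi'$ be a holomorphic left inverse of $F'$ near $F'(K_1)$. Both assertions follow from (H1) applied to $\rho_L\circ\pi'$, extended by zero near $P$ for the second assertion. ∎

**Lemma 2.** *Let $K_0\subset K\subset K\cup B$ be Runge compacts in $X$, with $K_0\cap B=\varnothing$ and $\overline{K\setminus B}\cap\overline{B\setminus K}=\varnothing$. Suppose that $B$, $C=K\cap B\ne\varnothing$, and a set $C_1\supset C$ are compact and convex in one chart, and that $K=K_0\cup C_1$.*

*Let $F$ embed $K$, and let $P$ be a Runge compact with $K\cap F^{-1}(P)\subset K_0^\circ$. Then $F$ can be approximated near $K$ by embeddings of $K\cup B$ that map $B$ outside $P$.*

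*Proof.* Identify the chart with an open set in $\mathbb C^n$, with $0\in C$. By Lemma 1, we may assume that $F(C_1)$ and $P\cup F(K_0)$ are Runge. Choose a Runge compact neighbourhood $S$ of $P\cup F(K_0)$ that misses $F(C)$.

We first find global coordinates in which the extension problem has a continuous solution in the form of a graph. Extend $F$ to an injective holomorphic map $\Theta$ near $C_1\times\{0\}\subset\mathbb C^n_z\times\mathbb C^q_w$. By (AL), $\Theta$ is a limit of automorphisms on a neighbourhood of this set. Choose a convex open set $C^+\supset C$ and $\varepsilon>0$ such that $\overline{C^+}\times\{|w|\le\varepsilon\}$ lies in this neighbourhood and is mapped by $\Theta$ outside $S$.

Let $\Omega\supset B$ be bounded, open and convex. Choose a continuous function $\lambda\ge0$ on $\overline\Omega$ that vanishes near $C$ and satisfies $e^{-\lambda(z)}z\in C^+$. For $\mu>\varepsilon^{-1}\max\lambda$, put
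$$\Theta_1(z,w)=\Theta(e^{-\mu w_1}z,w),\qquad \sigma(z)=(\lambda(z)/\mu,0,\dots,0).$$
Then $\Theta_1$ still extends $F$, and it maps the graph of $\sigma$ over $\overline\Omega$ outside $S$. It is a limit of automorphisms near the union of this graph and $C_1\times\{0\}$.

Use one of these automorphisms as a new coordinate system on $\mathbb C^N$. In the new coordinates, a fixed neighbourhood of the graph of $\sigma$ misses $S$. Also $F=(a,b)$, where $a$ is as close to the identity and $b$ as close to $0$ as we wish near $C_1$.

By (S), write $a\circ\alpha=\beta$ near $C$, and replace $F$ by $F\circ\alpha$. This is a small change of the original embedding. The first component of $F$ now extends, by $\beta$, to a holomorphic map $h$ near $K\cup B$. It is close to the identity near $C_1\cup B$. Hence it is an injective immersion there, and $h(B)\subset\Omega$.

Near $C$ we have $F=(h,\varphi\circ h)$, where $\varphi=b\circ a^{-1}$ is small on a fixed neighbourhood of $C$. Cut off $\varphi$ and add it to $\sigma$. The resulting graph still misses $S$. By (K), there are holomorphic maps $\varphi_\nu:\Omega\to\mathbb C^q$ whose graphs miss $S$ and which converge to $\varphi$ near $h(C)$.

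Solving a Cousin problem with bounds gives $\varphi_\nu\circ h-\varphi\circ h=u_\nu-v_\nu$, where $u_\nu\to0$ near $K$ and $v_\nu\to0$ near $B$. Define
$$F_\nu=F+(0,u_\nu)\ \text{ near }K,\qquad F_\nu=(h,\ \varphi_\nu\circ h+v_\nu)\ \text{ near }B.$$
For large $\nu$, the map $F_\nu$ embeds $K$. It embeds $C_1\cup B$ because $h$ does. Finally, $F_\nu(B)$ lies within distance $o(1)$ of $\mathbb C^N\setminus S$, while $P\cup F_\nu(K_0)$ stays in a fixed compact subset of $S^\circ$. So these two sets are disjoint for large $\nu$. Since $K=K_0\cup C_1$, the lemma follows. ∎

Now fix a holomorphic vector bundle $E\to X$ of rank $q$ and a trivialization of $TX\oplus E$. A *frame* for an embedding $F$ of $K$ is a continuous complex bundle map $\Lambda:E|_K\to\mathbb C^N$ such that $dF\oplus\Lambda$ is a null-homotopic map $K\to GL_N(\mathbb C)$.

**Proposition 3.** *Let $K\subset K'$ be Runge compacts in $X$, and let $F$ be an embedding of $K$ with a frame $\Lambda$. Let $P$ be a Runge compact disjoint from $F(\partial K)$. Then $F$ can be approximated near $K$ by embeddings $F'$ of $K'$ that have a frame extending $\Lambda$ and satisfy $F'(K'\setminus K)\cap P=\varnothing$.*

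*Proof.* We follow the exhaustion scheme, keeping the preimage of $P$ inside $K^\circ$.

*Noncritical step.* For $x\in\{\rho=t_*\}$, choose a closed coordinate ball $V$ around $x$, disjoint from $K$, on which $\rho$ is strictly convex. Choose $\chi\ge0$, supported in $V$, with $\chi(x)>0$ and $\rho+\chi$ strictly psh. Let $V'\subset V$ be a ball around $x$ on which $\rho+\chi>t_*$.

Use finitely many such balls in (1). Lemma 2 then extends the embedding from $L=\{\rho_{j-1}\le0\}$ to $\{\rho_j\le0\}$, with
$$K_0=\{\rho_{j-1}+\chi_j\le0\},\qquad C_1=L\cap V_j,\qquad B=\{\rho_j\le0\}\cap V'_j.$$
Frames survive small perturbations. They extend across a noncritical step because the larger set deformation retracts onto the smaller.

*Handle $L\cup D$.* By Lemma 1, we may assume that $P\cup F(L)$ is Runge. By (H4), $F$ extends continuously from a neighbourhood of $L$ over $D$, with $F(D\setminus L)$ outside $P\cup F(L)$. Extend $dF\oplus\Lambda$ to a null-homotopic map on $L\cup D$, and apply (G). Since $2\dim D<2N$, general position makes $F$ injective on $L\cup D$. Now (M) gives the required framed embedding. ∎

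Taking $P=\varnothing$ and passing to a limit shows that *a Stein manifold that immerses in $\mathbb C^N$, $N\ge n+2$, admits an injective holomorphic immersion in $\mathbb C^N$*. The rest of the proof concerns properness.

## 4. Compressing the target

In this section, $U\subset\mathbb C^m$ is open and $A\subset U$ is a closed analytic set of codimension at least two, possibly empty.

Let $Q_0\subset Q$ be compact sets with $Q_0\subset U$. A *compression of $Q$ relative to $Q_0$* is a pair $(r,\psi)$, where $r$ is a continuous map from an open neighbourhood of $Q$ into $U$, $\psi$ is an automorphism of $\mathbb C^m$, and
$$r=\psi\quad\text{near }Q_0\cup r^{-1}(A).$$

The set $r^{-1}(A)$ is closed and analytic of codimension at least two in the domain of $r$. Suppose $(r',\psi')$ is a compression into this new pair, relative to $Q_0$, with $\psi'$ close enough to the identity on $Q_0$. Then $(r\circ r',\psi\circ\psi')$ is a compression into $(U,A)$. Thus compressions can be composed.

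A *tube* is the image of $\overline{\mathbb D}^{m-1}\times\mathbb C$ under an automorphism of $\mathbb C^m$. Translation in the last factor defines its *flow*, a complex one-parameter group of automorphisms that preserves the tube.

**Proposition 4.** *The following hold for all $U$ and $A$.*

$(T_m)$, $m\ge1$. *For every nonempty compact convex set $Q\subset U$, there are a tube $T$ with $Q\subset T^\circ$ and a continuous map $r:T\to U$. The map $r$ is constant outside a compact set and is the identity near $Q\cup r^{-1}(A)$ in $T$.*

$(C_m)$, $m\ge2$. *Let $Q$ and $Q_1$ be compact and convex, with $\varnothing\ne Q\cap Q_1\subset U$. There are compressions $(r,\psi)$ of $Q$ relative to $Q\cap Q_1$ with $\psi$ arbitrarily close to the identity on $Q_1$.*

Statement $(T_1)$ is trivial, since then $A=\varnothing$ and $T=\mathbb C$. We prove $(T_{m-1})\Rightarrow(C_m)\Rightarrow(T_m)$.

### Proof that $(T_{m-1})$ implies $(C_m)$

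After enlarging $Q$ slightly, it suffices to define $r$ on $Q$. There are finitely many closed half-spaces, each containing $Q_1$ in its interior, whose common intersection with $Q$ lies in $U$. By composing compressions, we may treat one half-space at a time.

So use affine coordinates $(s,y)\in\mathbb C\times\mathbb C^{m-1}$ with
$$Q^-:=Q\cap\{\operatorname{Re}s\le0\}\subset U,\qquad Q_1\subset\{\operatorname{Re}s<0\}.$$
Write $Q_s,U_s,A_s$ for the slices over $s$. The set $A$ has only countably many irreducible components. After moving the half-space slightly, we may therefore assume that $A_s$ has codimension at least two in $\mathbb C^{m-1}$ for every $s\in i\mathbb R$.

Let $I=s(Q)\cap i\mathbb R$. We may assume that $I$ is a nondegenerate interval. We shall construct $r$ on $Q^-$ so that the face over $I$ is mapped outside $A$.

*Step 1: tubes over subintervals.* For each $\sigma\in I$, apply $(T_{m-1})$ to a compact convex neighbourhood of $Q_\sigma$ in $U_\sigma$. The resulting map has compact image. The set where it is not locally the identity has compact image disjoint from $A_\sigma$. Hence the same map works for all nearby slices.

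We can therefore divide $I$ into consecutive closed intervals $I_1,\dots,I_l$ with the following data. There are open discs $\Delta_j\supset I_j$ disjoint from $s(Q_1)$, tubes $T_j$, compact convex sets $G_j\subset T_j^\circ$, and continuous maps $r_j$ on $T_j$ with compact image, such that for $s\in\Delta_j$,
$$Q_s\subset G_j^\circ,\qquad r_j(T_j)\subset U_s,\qquad r_j=\mathrm{id}\ \text{ near } G_j\cup r_j^{-1}(A_s). \tag{2}$$
In particular, $r_j^{-1}(A_s)\subset A_s\cap r_j(T_j)$. Let $\phi^j_\xi$, $\xi\in\mathbb C$, be the flow of $T_j$.

*Step 2: shrinking the slices at the division points.* Let $b_j$ be the common endpoint of $I_j$ and $I_{j+1}$. Since $A_{b_j}$ has codimension at least two, the orbits that meet it fill a set of measure zero. Choose $p_j\in G_j^\circ\cap G_{j+1}^\circ$ whose orbits under $\phi^j$ and $\phi^{j+1}$ both miss $A_{b_j}$.

By compactness, there are an open ball $B_j\subset G_j^\circ\cap G_{j+1}^\circ$ around $p_j$ and a small disc $\delta_j\Subset\Delta_j\cap\Delta_{j+1}$ around $b_j$ such that
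$$\phi^i_\xi(B_j)\cap r_i^{-1}(A_s)=\varnothing\qquad(i=j,j+1;\ \xi\in\mathbb C;\ s\in\delta_j). \tag{3}$$
Take the closures of the $\delta_j$ pairwise disjoint, each meeting only its two adjacent intervals.

Let $\Sigma$ be a compact rectangle in the closed left half-plane containing $s(Q^-\cup Q_1)$. For small $a>0$, choose polynomials $g_j$ that closely approximate $a\log(b_j-s+e^{-1/a^2})$ on $\Sigma$. As $a\to0$:

- $e^{g_j}\to1$ uniformly on $\Sigma\setminus\delta_j$;
- the values of $e^{g_j}$ on $\Sigma$ approach the interval $[0,1]$ uniformly;
- $e^{g_j(b_j)}\to0$.

Let $\kappa_s$ be the composition of the maps $y\mapsto p_j+e^{g_j(s)}(y-p_j)$. For small $a$, the automorphism $\kappa(s,y)=(s,\kappa_s(y))$ is close to the identity on $Q_1$. By convexity of the $G_j$,
$$\kappa(Q^-)\subset U,\qquad \kappa_s(Q_s)\subset G_j^\circ\ \ (s\in I_j),\qquad \kappa_{b_j}(Q_{b_j})\subset B_j. \tag{4}$$

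*Step 3: moving the other slices along the tubes.* Remove from $I$ a small open interval around each $b_j$, on whose closure $s\in\delta_j$ and $\kappa_s(Q_s)\subset B_j$. Disjoint closed intervals $J_j\subset I_j$ remain. Choose convex open neighbourhoods $O_j\Subset\Delta_j$ of the $J_j$, with disjoint closures, such that $\overline{O_j}\cap I\subset I_j$ and $\kappa_s(Q_s)\subset G_j^\circ$ for $s\in\overline{O_j}$.

Choose $R$ so large that $\phi^j_\xi(G_j)$ misses the compact set $r_j(T_j)$ whenever $|\xi|\ge R$. The compact set $(\Sigma\setminus O_j)\cup J_j$ has connected complement. By Runge's theorem, there is a polynomial $\xi_j$ that is arbitrarily small on $\Sigma\setminus O_j$ and has modulus greater than $R$ on $J_j$. Put
$$\psi_s=\phi^l_{\xi_l(s)}\circ\dots\circ\phi^1_{\xi_1(s)}\circ\kappa_s,\qquad \psi(s,y)=(s,\psi_s(y)).$$

Choose $\xi_1,\xi_2,\dots$ in this order. Make each $\xi_j$ so small on $\Sigma\setminus O_j$ that its flow there barely moves the compact sets already produced. Then $\psi$ is close to the identity on $Q_1$, and (3) and (4) give:

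- $\psi_s(Q_s)\subset U_s$ for $s\in\Sigma\setminus\bigcup_j O_j$;
- $\psi_s(Q_s)\subset T_j^\circ$ for $s\in\Sigma\cap\overline{O_j}$;
- $\psi_s(Q_s)\subset G_j^\circ$ for $s\in(\Sigma\cap\partial O_j)\cup(I_j\setminus O_j)$;
- $\psi_s(Q_s)\cap r_j^{-1}(A_s)=\varnothing$ for $s\in I_j$.

The last property follows from the choice of $R$ on $J_j$, and from (3) on the rest of $I_j$.

*Step 4: the map $r$.* On $Q^-$, define $r(s,y)=(s,r_j(\psi_s(y)))$ if $s\in O_j$, and $r=\psi$ elsewhere. By (2) and the four properties above, $r$ is continuous, takes values in $U$, and equals $\psi$ near $(Q\cap Q_1)\cup r^{-1}(A)$. It maps the convex face $Q\cap\{\operatorname{Re}s=0\}$ into $U\setminus A$. Extend $r$ to $Q\cap\{\operatorname{Re}s\ge0\}$ by composing with a retraction onto this face. ∎

### Proof that $(C_m)$ implies $(T_m)$

After scaling, $Q$ lies in the open unit ball. Apply $(C_m)$ to a large closed ball and a small convex neighbourhood of $Q$, obtaining $(r_1,\psi)$. It suffices to solve the tube problem for the set $r_1^{-1}(A)$ in the large ball, with $\overline{\mathbb D}^m$ in place of $Q$. Indeed, a solution $(T,r_2)$ gives the solution $(\psi(T),\ r_1\circ r_2\circ\psi^{-1})$ of the original problem. So assume that $U$ is a ball centred at $0$ and containing $5\overline{\mathbb D}^m$.

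After a unitary change of coordinates, $A$ contains no piece of a line parallel to the $y_1$-axis. To see this, consider the analytic set of pairs $(x,v)$ with $x+tv\in A$ for all small $t$. If its projection to $v$ had positive measure, Sard's theorem would give a local holomorphic section $x(v)$. For generic small $t$, the map $v\mapsto x(v)+tv$ would be locally biholomorphic with values in $A$, which is impossible.

For large $k$, consider the automorphism and the tube
$$\Psi(y)=\big(y_1+(y_2/3)^k,\ \dots,\ y_{m-1}+(y_m/3)^k,\ y_m\big),\qquad T=\{|\Psi_i|\le2\text{ for } i<m\}.$$
Then $\overline{\mathbb D}^m\subset T^\circ$. Induction on the coordinates gives $T\cap\{|y_1|\le5\}\subset5\overline{\mathbb D}^m$.

On $T'=T\cap\{4\le|y_1|\le5\}$, the same induction gives $\frac12\le|\Psi_i-y_i|\le7$ for $i<m$. Since $y_{i+1}=3(\Psi_i-y_i)^{1/k}$, the map
$$(y_1,\Psi_1,\dots,\Psi_{m-1}):T'\to\{4\le|y_1|\le5\}\times2\overline{\mathbb D}^{m-1}$$
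is a finite unbranched covering. On its inverse branches, $y_2,\dots,y_m$ have derivatives of size $O(1/k)$.

Lifting the radial contraction of the polydisc gives a deformation retraction $\pi$ of $T'$ onto the bordered surface $\Gamma=T'\cap\{\Psi_1=\dots=\Psi_{m-1}=0\}$. It preserves $y_1$ and moves points by $O(1/k)$.

We claim that, for large $k$, no component of $\pi(A\cap T')$ meets both $\{|y_1|=4\}$ and $\{|y_1|=5\}$. Such a component would contain a continuum of diameter at least $1/4$ lying in one sheet of $\Gamma$ over a disc of radius $1/4$. On this continuum, $y_2,\dots,y_m$ vary by $O(1/k)$. A Hausdorff limit as $k\to\infty$ would be a nondegenerate continuum in $A$ contained in a line parallel to the $y_1$-axis. This was excluded, so the claim holds.

Hence there is a smooth function $h:\Gamma\to[0,1]$ that is $0$ near $|y_1|=4$, is $1$ near $|y_1|=5$, and takes only the values $0$ and $1$ on $\pi(A\cap T')$. Let $t\in(0,1)$ be a regular value of $h$. Set $r=\mathrm{id}$ on the compact set
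$$T_0=(T\cap\{|y_1|\le4\})\cup\{h\circ\pi\le t\}.$$

The boundary of $T_0$ in $T$ is $\{h\circ\pi=t\}$. It misses $A$ and deformation retracts onto finitely many circles. Since $A$ has codimension at least two, $U\setminus A$ is connected and simply connected. So the inclusion of this boundary in $U\setminus A$ is null-homotopic. We can therefore extend $r$ over $T\setminus T_0$ with values in $U\setminus A$, constant outside a compact set. ∎

**Proposition 5.** *Let $P\subset P'$ be a noncritical step in $\mathbb C^N$, with $P\subset U$. There are compressions $(r,\psi)$ of $P'$ relative to $P$ with $\psi$ arbitrarily close to the identity on $P$.*

*Proof.* Let $x\in\{\rho=t_*\}$. By (E), there are global coordinates in which $\{\rho\le t_*\}$ lies in a closed ball and touches its boundary only at $x$. In particular, it is strictly convex at $x$.

Let $V'$ be a sufficiently small closed ball around $x$ in these coordinates, and let $\rho'$ be $C^2$-close to $\rho-t_*$. Then $\{\rho'\le0\}\cap V'$ is convex. Moreover, each point of $V'$ with $\rho'>0$ is separated from all of $\{\rho'\le0\}$ by the tangent hyperplane at the nearest boundary point.

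Use such balls in (1), and write $P_j=\{\rho_j\le0\}$. In the $j$-th coordinate system, apply $(C_N)$ with $Q=P_j\cap V'_j$ and with $Q_1$ the convex hull of $P_{j-1}$. By the separation property, $Q\cap Q_1=Q\cap P_{j-1}$. Extending $r$ by $\psi$ near $P_{j-1}$ gives a compression of $P_j$ relative to $P_{j-1}$. Construct these compressions successively and compose them. ∎

## 5. Proof of Theorem A

The implication (a)⇒(b) is clear, and (b)⇒(c) is the tubular neighbourhood theorem. Assume (c). By Grauert's theorem, we may take $E$ holomorphic. Its total space is a Stein manifold of dimension $N$. Extend the trivialization of $TE|_X=TX\oplus E$ to all of $TE$.

Let $P\subset\mathbb C^N$ be a Runge compact, and let $c$ be a continuous map from a neighbourhood of $P$ to $\mathcal C$. Put $S=P\cap c^{-1}(X)$ and $K=c(S)$. We call $(P,c)$ *admissible* if:

(i) near $S$, the map $c$ is an injective holomorphic map into $E$;

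(ii) $dc:S\to GL_N(\mathbb C)$ is null-homotopic;

(iii) $K$ is a Runge compact in $X$.

Then $F=c^{-1}|_X$ embeds $K$, and $F^{-1}(P)=K$ near $K$. Primes and subscripts on $S,K,F$ will refer to the corresponding pair.

Choose a Stein Runge neighbourhood $M$ of $K$ on which $F$ is defined. For a small neighbourhood $U$ of $P$, the set $A=U\cap c^{-1}(X)$ is a closed submanifold of $U$ of codimension $q$. It lies in $F(M)$, and (i) and (ii) hold along it. By (H3), $(P',c)$ is admissible for every Runge compact $P'\subset U$.

We say that $c'$ *approximates $c$ over $P$* if, for a fixed small neighbourhood $G$ of $S$, the map $c'$ is holomorphic and arbitrarily close to $c$ on $G$, and $c'(P\setminus G)$ misses $X$. Any holomorphic approximation of $c$ near $S$ extends to such a map: interpolate between it and $c$ in a region where both avoid $X$.

**Proposition 6.** *Let $(P,c)$ be admissible and $L\subset X$ compact. There are admissible pairs $(P',c')$ with $P\subset P'$ and $L\subset K'$, such that $c'$ approximates $c$ over $P$.*

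*Proof.* The map $f=c^{-1}$ is defined near a small Runge compact neighbourhood $K_0\subset X$ of $K$, regarded as a subset of $E$. Write
$$f(x,v)=F(x)+\Lambda(x)v+R(x,v),$$
where $R$ vanishes to second order along $X$. By (ii), $\Lambda$ is a frame.

Let $K'\supset K_0\cup L$ be a Runge compact. Proposition 3 and Lemma 1 give a framed embedding $F'$ of $K'$ that approximates $F$ near $K_0$, maps $K'\setminus K_0$ outside $P$, and makes $P'=P\cup F'(K')$ Runge.

The linear maps $E_x\to\mathbb C^N$ complementary to $dF'_x$ form a holomorphic bundle with homogeneous fibre. By the Oka–Grauert principle, we may therefore choose a holomorphic frame $\Lambda'$ that approximates $\Lambda$ on $K_0$. Approximate $R$ near $K_0$ by a global holomorphic map $R'$ vanishing to second order along $X$.

Then $f'=F'+\Lambda'v+R'$ is biholomorphic near $K'\subset E$ and approximates $f$ near $K$. Define $c'=f'^{-1}$ near $F'(K')\cup S$, and extend it over $P$ as above. Then $S'=F'(K')$, and $(P',c')$ is admissible. ∎

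**Proposition 7.** *Let $(P,c)$ be admissible, and let $P'\supset P$ be a closed ball. There are admissible pairs $(P',c')$ such that $c'$ approximates $c$ over $P$.*

*Proof.* We follow the exhaustion scheme in $\mathbb C^N$. We have already seen that restriction preserves admissibility.

*Noncritical step $P\subset P'$.* Apply Proposition 5 to $(U,A)$, and set $c'=c\circ r$. Near $S'$ we have $c'=c\circ\psi$, so (i) and (ii) hold. For the same reason, the compact set $K'$ is relatively open in $(\psi^{-1}\circ F)^{-1}(P')\subset M$. So (iii) follows from (H3).

*Handle $P\cup D$.* After composing $c$ with a small generic translation, we may assume that $D$ and $\partial D$ are transverse to $A$. Choose Runge compacts $P\Subset P_0\Subset P_1\subset U$ with $P_0\cup D$ Runge.

*Step 1: a smooth solution.* Since $\mathcal C$ is contractible, $c$ extends continuously from a neighbourhood of $P_1$ to $\mathbb C^N$. All changes in this step are made away from $P_1$.

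Make $c|_D$ smooth near the preimage of $X$ and transverse to $X$. Then $Y=D\cap c^{-1}(X)$ is a compact manifold of dimension $\dim D-2q\le n-2$, possibly empty. By (H4), $c|_Y$ is homotopic to a map that sends $Y\setminus P_1$ outside $K_1$. Extend this homotopy over a tubular neighbourhood of $Y$ in $D$, without changing $Y$.

By (ii), $dc$ extends from a neighbourhood of $S_1$ to a map $\mathbb C^N\to GL_N(\mathbb C)$. Apply (G), with this map, to a neighbourhood of $Y$ in $D$. Then use general position to restore transversality and to make $c$ injective on the new $Y$. These changes are $C^0$-small, so $c(Y\setminus P_1)$ still misses $K_1$.

Now $c$ is injective on $S_1\cup Y$. Its differential is complex linear and invertible along $D$ near $Y$, and is null-homotopic on $S_1\cup Y$. Thus $Z=c(Y)$ is a totally real submanifold of $X$ with $\partial Z\subset K$. Fix a neighbourhood $O\Subset K_0^\circ$ of $K$, and let $W$ be given by (H5).

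*Step 2: controlling the hull.* We perturb $c|_Y$ by a $C^1$-small amount, away from $P_0$, so that the hull of $K\cup Z$ lies in $W$. As in Lemma 1, it suffices to exclude from the hull one small closed Runge coordinate ball $\Delta$ disjoint from $K\cup Z$.

The set $K\cup c(Y\cap P_1)=F^{-1}((P\cup D)\cap P_1)$ is Runge, so its hull misses $\Delta$. Cover $\overline{Y\setminus P_1}$ by small closed cells $\sigma_i$, and add their images one at a time.

Near $c(\sigma_i)$, choose coordinates in which $Z$ is a graph over $\mathbb R^d$, where $d<n$. On this small graph, the function $z_n$ is a $C^1$-limit of polynomials in $z_1,\dots,z_d$. A small perturbation therefore places $c(\sigma_i)$ in a smooth hypersurface $\{h=0\}$ of a small coordinate ball $\Delta_i$. We may assume that $\Delta$ and $\Delta_i$ are disjoint and that their union is Runge.

Choose a function in $\mathcal O(X)$ that is close to $h$ on $\Delta_i$ and close to $1$ on $\Delta$. After another small perturbation, $c(\sigma_i)$ lies in its zero set, which misses $\Delta$. By (H1) and (H2), the hull still misses $\Delta$ after $c(\sigma_i)$ is added.

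Extend the total perturbation to a $C^1$-small perturbation of $c$ with the same $Y$, keeping $dc$ complex linear along $D$ near $Y$.

*Step 3: holomorphic approximation.* Regard $E$ as a closed submanifold of a Euclidean space. The set $S_0=P_0\cap A$ is Runge, so $c$ can be approximated near $S_0$ by a polynomial map. Use this polynomial near $P_0$, join its $1$-jet along $D$ to that of $c$ near $Y$, and extend over the rest of $D$. Apply (M) on $P_0\cup D$, and compose with a holomorphic retraction onto $E$.

We obtain a holomorphic map $c'$ that is $C^1$-close to $c$ on a fixed relative neighbourhood of $S_0\cup Y$ in $P_0\cup D$. Interpolate with $c$ where both maps avoid $X$. Then (i) and (ii) hold on $P_0\cup D$. By transversality, $Z'=c'(D\cap c'^{-1}(X))$ is $C^1$-close to $Z$.

Let $K'$ be the set associated with $(P\cup D,c')$. It is the union of $Z'$ and a compact set close to $K$. By Step 2, (H1) and (H5), its hull lies in $O\cup Z'$. The map $F'=c'^{-1}|_X$ is holomorphic near this set. Hence $F'(\widehat{K'})\subset P\cup D$ by (H1), and so $\widehat{K'}=K'$. This proves (iii). ∎

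*End of the proof of Theorem A.* Start with $P=\{0\}$ and a local biholomorphism $c$ into $E$ with $c(0)\in X$. Apply Propositions 6 and 7 alternately, choosing each ball to contain the preceding set in its interior. We obtain admissible pairs $(P_j,c_j)$, where $P_j$ is the closed ball of radius $R_j\to\infty$, and the sets $K_j\subset K_{j+1}^\circ$ exhaust $X$.

Each new map approximates the preceding one and has no additional preimages of $X$ in the preceding set. We can therefore arrange that
$$|F_{j+1}-F_j|<\varepsilon_j\ \text{ on }K_j,\qquad |F_{j+1}|>R_j-1\ \text{ on }K_{j+1}\setminus K_j,$$
with $\varepsilon_j$ as small as we wish.

Let $\varepsilon_j$ decrease fast enough, with $\sum\varepsilon_j<1$. Then $F=\lim F_j$ is so close to $F_j$ on $K_j$ that it embeds $K_{j-1}$, for every $j$. Thus $F:X\to\mathbb C^N$ is an injective holomorphic immersion. Since $|F|>R_j-2$ on $K_{j+1}\setminus K_j$, it is proper. ∎

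## 6. Proof of Corollary B

Suppose that $TX\oplus E$ is trivial and that $E$ has a nowhere vanishing section. Attach to the closed unit disc bundle of $E$ the cone over the image of a unit section. The resulting space deformation retracts onto the cone, so it is contractible. It contains the open disc bundle as an open set and $X$ as a closed set. Thus (c) holds.

1. Take for $E$ the sum of the normal bundle of the immersion and a trivial line bundle.
2. Take for $E$ the trivial bundle of rank two.
3. Over a $d$-dimensional complex, $TX$ has a complement of rank $[d/2]$ in a trivial bundle. Add one trivial line bundle, or two if $d\le1$.
4. A complement $E$ of rank $q$ exists, and its Euler class is the stated component of $c(TX)^{-1}$. Since $d\le2q$, this class is the only obstruction to a nowhere vanishing section. Conversely, the normal Euler class of a closed submanifold of Euclidean space vanishes.
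5. Write $\mathbb C^{n+q}=D(E)\cup_{S(E)}Z$, where $D(E)$ is a closed tubular neighbourhood of $X$. Put $E'=h^*E$. The bundle $TX'\oplus E'$ is stably trivial, hence trivial, since its rank is in the stable range. Attach $D(E')$ to $Z$ by the natural map $S(E')\to S(E)$. By the gluing lemma for homotopy equivalences, the resulting space is contractible. So (c) holds for $X'$. ∎
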